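\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\into}{\hookrightarrow}
\newcommand{\st}{\rightsquigarrow}

\begin{document}

\title{A sublinear constant for symplectic embeddings of polydisks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the constant in Guth's embedding theorem for $2n$--dimensional polydisks is $O(n^{0.27})$, measured in areas. We also show that the growth exponent of this constant is determined by the stabilized embedding problem of a disk into a ball.
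\end{abstract}

\maketitle

\section{Introduction}

Let $D(a)\subset\C$ be the open disk of area $a$. A polydisk is a product $P(a)=D(a_1)\times\dots\times D(a_n)$ with the standard symplectic form, and we call the numbers $a_j$ its factors. We write $P^n(a)$ for the cube with $n$ factors equal to $a$. Likewise $E(a)=\{\sum\pi|z_j|^2/a_j<1\}$ is the ellipsoid with axes $a_j$, and $B^{2n}(a)=E(a,\dots,a)$. All sizes are areas: for $c>0$, the set $cU$ is the image of $U$ under $z\mapsto\sqrt c\,z$. The arrow $\into$ stands for a symplectic embedding.

If $P(a)\into P(b)$, then Gromov's non--squeezing theorem \cite{gromov} and the preservation of volume give
\begin{equation}\label{eq:necessary}
\min_j a_j\le\min_j b_j,\qquad a_1\cdots a_n\le b_1\cdots b_n .
\end{equation}
Guth \cite{guth} discovered that these conditions are also sufficient up to a dilation that depends only on $n$; the case $n=2$ goes back to Traynor \cite{traynor}. In other words,
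\[
C_n=\inf\{\,C : P(a)\into C\,P(b)\text{ for all } a,b\in\R^n_{>0}\text{ satisfying \eqref{eq:necessary}}\,\}
\]
is finite. Hind and Kerman \cite{HK} found an obstruction which implies that $C_n\ge2$ for $n\ge3$.

How well \eqref{eq:necessary} describes the embedding problem in high dimension depends on the growth of $C_n$. Guth's proof composes on the order of $n$ embeddings, each with a constant loss, so as written it gives an exponential bound. We know of no better estimate in the literature. Subsequent work on stabilized embeddings has concentrated on four--dimensional domains times $\C^N$ and on obstructions, see \cite{hind,siegel} and the survey \cite{survey}. The higher dimensional constructions in \cite{BH,packing} deal with ellipsoids and unions of balls.

The basic step in \cite{guth} is the \emph{catalyst map}, in which a small factor helps to squeeze a large one at the expense of a third. Its sharp form \cite{HK} reads
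\[
P(1,R,R)\into P(2+\varepsilon,2+\varepsilon)\times\C\qquad\text{for all } R,\varepsilon>0 .
\]
One small factor is exchanged for two of twice the area. The sum of the reciprocals of the small factors does not increase under this exchange. Hence, however it is iterated, it cannot produce $k$ factors that are all smaller than $k$.

\subsection{Statements of the results}

Our main result is that $C_n$ grows much more slowly than this linear barrier suggests.

\begin{theorem}\label{thm:main}
There is an absolute constant $K$ with the following property. For every $n$ and all $a,b\in\R^n_{>0}$ satisfying \eqref{eq:necessary},
\[
P(a)\into Kn^{0.27}\,P(b).
\]
\end{theorem}

In terms of radii, the dilation is $O(n^{0.135})$. The proof passes through a version of the problem in which volume plays no role.

\begin{definition}\label{def:stable}
An open set $U\subset\C^u$ \emph{stably embeds} in an open set $V\subset\C^v$, written $U\st V$, if for some $N\ge\max\{u,v\}$ every relatively compact open subset of $U\times\C^{N-u}$ symplectically embeds in $V\times\C^{N-v}$.
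\end{definition}

The dimensions $u$ and $v$ need not agree. Put
\[
\beta(k)=\inf\{c: D(1)\st B^{2k}(c)\},\qquad \gamma(k)=\inf\{c: D(1)\st P^k(c)\}.
\]
The inclusions $B^{2k}(c)\subset P^k(c)\subset B^{2k}(kc)$ determine $\gamma(k)$ from $\beta(k)$ only up to a factor $k$. We show that, at the level of exponents, the favorable end of this range is the true one, and that nothing more is lost when volume is taken into account.

\begin{theorem}\label{thm:equivalence}
Let $\alpha\ge0$. Then $C_n\le n^{\alpha+o(1)}$ if and only if $\beta(k)\le k^{1+\alpha+o(1)}$.
\end{theorem}

Theorem \ref{thm:main} follows from Theorem \ref{thm:equivalence} and Theorem \ref{thm:ball}, which gives $\beta(k)\le 4k^{\kappa}$ with $\kappa=1.2692\ldots$ The main new step is Proposition \ref{prop:sparse}. A point of a ball has few large coordinates, although which ones are large varies from point to point. We use a sparse error detecting code to let all the coordinates share a small supply of catalysts.

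We do not determine the order of growth of $C_n$, and in particular we do not decide whether $C_n$ is bounded. The Ekeland--Hofer capacities \cite{EH2} give $\beta(k)\ge k$. By Theorem \ref{thm:equivalence}, the equality $C_n=n^{o(1)}$ holds exactly when this bound is sharp up to a factor $k^{o(1)}$.

\subsection{Applications}

\subsubsection{Convex toric targets.}
Let $\Omega\subset\R^n_{\ge0}$ be a compact convex set with nonempty interior that is closed under decreasing coordinates. Let $X_\Omega=\{z:(\pi|z_1|^2,\dots,\pi|z_n|^2)\in\Omega\}$, and let $\delta$ be the largest number with $(\delta,\dots,\delta)\in\Omega$. Gutt and Hutchings \cite{GH} proved that $P^n(c)\into X_\Omega$ forces $c\le\delta$. The two hypotheses of the next statement are therefore necessary for $P(a)\into X_\Omega$.

\begin{corollary}
If $\min_j a_j\le\delta$ and $\vol P(a)\le\vol X_\Omega$, then $P(a)\into 2eKn^{0.27}X_\Omega$.
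\end{corollary}

\begin{proof}
Let $c\in\Omega$ maximize $c_1\cdots c_n$. By convexity $\Omega\subset\{\sum x_j/c_j\le n\}$, so $\vol X_\Omega=\vol\Omega\le e^nc_1\cdots c_n$. The midpoint $b$ of $c$ and $(\delta,\dots,\delta)$ satisfies $P(b)\subset X_\Omega$, and \eqref{eq:necessary} holds for the pair $a$, $2eb$. Apply Theorem \ref{thm:main}.
\end{proof}

\subsubsection{Tight neighborhoods.}
Hern\'andez--Corbato, Mart\'in--Merch\'an and Presas \cite{HMP} used Guth's theorem to show that a thin enough product of a closed contact manifold with a disk is tight. Theorem \ref{thm:main} bounds the loss in that step of their argument. Let $(M,\eta)$ be a closed manifold with a contact form. Equip $M\times\C^m$ with $\eta+\lambda$, where $\lambda=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$.

\begin{corollary}
If $M\times P^k(b)\times\C$ is tight, then $M\times D(a)$ is tight for $a=b/(K(k+1)^{0.27})$.
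\end{corollary}

\begin{proof}
The argument is that of \cite[Section 3]{HMP}, and only the constant is new. By \cite{CMP}, the product of an overtwisted manifold with a large enough disk is overtwisted. So if $M\times D(a)$ is overtwisted, then $M\times D(a)\times P^k(R)$ is overtwisted for some $R\ge a$. Theorem \ref{thm:main} gives $\Psi\colon D(a)\times P^k(R)\into P^k(b)\times\C$. Write $\Psi^*\lambda-\lambda=dg$, and let $\rho_t$ be the Reeb flow of $\eta$. Then $(x,z)\mapsto(\rho_{-g(z)}(x),\Psi(z))$ is a contact embedding into $M\times P^k(b)\times\C$, which is therefore overtwisted.
\end{proof}

\section{$D(1)$ stably embeds in $B^{2k}(4k^\kappa)$}\label{sec:ball}

The integer $N$ in Definition \ref{def:stable} can always be increased. It follows that $\st$ is transitive and compatible with products and dilations. It holds for inclusions, and $U\times U'\st U$.

We use freely the following consequences of Moser's argument \cite{moser} in dimension two, see also \cite{schlenk}. An open rectangle is symplectomorphic to the disk of the same area. Two smoothly embedded closed disks of equal area in a rectangle are related by an area preserving diffeomorphism of the rectangle. Diffeomorphic compact connected symplectic surfaces of equal area are symplectomorphic.

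\subsection{Wrapping around a punctured torus}

In the torus $(\R/10\Z)^2$, with coordinates $(t,p)$ and area form $dt\wedge dp$, consider the open sets
\[
\Sigma=\{0<t<1\}\cup\{0<p<1\},\qquad Q=\{1<t<3,\ 0<p<1\}\subset\Sigma .
\]
The surface $\Sigma$ is a punctured torus. The next statement is a version of Guth's Main Lemma \cite{guth}, which in turn builds on a construction of Polterovich. We include a proof because Section \ref{sec:cube} needs the additional control on $D(1)$.

\begin{lemma}\label{lem:wrap}
For every $R>2$ there is a symplectic embedding $D(R)\times D(R)\into\Sigma\times\C$ whose second component is bounded and which maps $D(1)\times D(R)$ into $Q\times\C$.
\end{lemma}

\begin{proof}
Identify the first disk with $\{1<t<R+1,\ 0<p<1\}\subset\R^2$ in such a way that $D(1)$ lies in $\{t<3\}$. Identify the second disk with $\{0<x<R,\ 0<y<1\}$. Take a smooth function $g\colon\R\to\R$ such that $g(t+10)=g(t)+1$ and $g'$ is supported in $(0,1)+10\Z$. Define
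\[
(t,p,x,y)\longmapsto\bigl(t \bmod 10,\ \ p+g'(t)x \bmod 10,\ \ x,\ \ y+g(t)\bigr).
\]
This map adds the differential of $g(t)x$ to the coordinates $(p,y)$, so it is symplectic. The coordinate $p$ changes only where $t\in(0,1)+10\Z$. Hence the image lies in $\Sigma\times\C$, and points with $1<t<3$ go to $Q\times\C$.

Suppose that $(t,p,x,y)$ and $(t',p',x',y')$ have the same image. Then $t'=t+10m$ with $m\in\Z$, and so $y-y'=m$. Since $|y-y'|<1$ we get $m=0$, and then all the coordinates agree.
\end{proof}

\subsection{A catalyst map into $E(2,3)$}

Hind and Kerman \cite{HK} embed the product of a disk and a thin punctured torus in a ball. We need an ellipsoid as the target, and we take the punctured torus to be the fiber surface of the trefoil. The construction is in the spirit of the embeddings obtained from polarizations in \cite{biran,opshtein} and from surfaces of section in \cite{edtmair}.

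\begin{proposition}\label{prop:trefoil}
For all $0<\delta<1$ and $R>0$ we have $P(1-\delta,R,R)\into E(2,3)\times\C$.
\end{proposition}

\begin{proof}
Let $S=\partial E(2,3)$. The Reeb flow of $\lambda|_S$ is
\[
\phi_\tau(z_1,z_2)=(e^{2\pi i\tau/2}z_1,\ e^{2\pi i\tau/3}z_2),
\]
and the polynomial $f=z_1^2-z_2^3$ satisfies $f\circ\phi_\tau=e^{2\pi i\tau}f$. Let $F=\{z\in S: f(z)\in\R_{>0}\}$ and $\mu=\lambda|_F$. The surface $F$ is transverse to the Reeb flow, so $d\mu$ is an area form.

The action $s\cdot(z_1,z_2)=(s^3z_1,s^2z_2)$ of $\R_{>0}$ multiplies $f$ by $s^6$, and each of its nonzero orbits meets $S$ once, transversally. This has two consequences. First, $F$ is diffeomorphic to the affine cubic $\{f=1\}$, which is a once punctured torus. Second, $0$ is a regular value of $f|_S$, so the closure of $F$ is a compact surface bounded by the trefoil $S\cap\{f=0\}$.

The trefoil is a Reeb orbit. Thus $\lambda$ does not vanish on it, and by Stokes' theorem $\lambda$ is positive on it for the boundary orientation. Removing a thin collar we obtain a compact surface $F_0\subset F$, of genus one and with connected boundary, such that $\mu>0$ on $\partial F_0$. The Liouville vector field of $\mu$ points outwards along $\partial F_0$, so its flow $\psi_s\colon F_0\to F_0$ is defined for all $s\le0$.

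The map
\[
F\times(0,1)\times(0,1)\to E(2,3),\qquad(\sigma,r,\tau)\mapsto\sqrt r\,\phi_\tau(\sigma)
\]
is injective: $r$ is the value of $\pi|z_1|^2/2+\pi|z_2|^2/3$ at the image point $z$, and $2\pi\tau$ is the argument of $f(z/\sqrt r)$. It pulls $\lambda$ back to $r(d\tau+\mu)$. Precompose it with the embedding
\[
(\sigma,r,\tau)\mapsto(\psi_{\log(\delta/r)}(\sigma),r,\tau),\qquad \sigma\in F_0,\quad \delta<r<1,\quad 0<\tau<1.
\]
We have $\psi_s^*\mu=e^s\mu$, and $\mu$ vanishes on its Liouville vector field. So the composition pulls $\lambda$ back to $r\,d\tau+\delta\mu$. This proves that
\[
D(1-\delta)\times(F_0,\delta\,d\mu)\into E(2,3).
\]
Finally, $\Sigma$ lies in the complement of an open disk in the torus, so a rescaled copy of $\Sigma$ embeds in $(F_0,\delta\,d\mu)$. Lemma \ref{lem:wrap}, rescaled, gives $P(R,R)\into(F_0,\delta\,d\mu)\times\C$ for every $R$.
\end{proof}

\subsection{Splitting an axis of an ellipsoid}

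Proposition \ref{prop:trefoil} can be applied to a single axis of any ellipsoid by the suspension argument of Buse and Hind \cite{BH}. Recall the extension after restriction principle \cite{EH1,schlenk}: a symplectic embedding in $\C^m$ of a neighborhood of a compact convex subset of $\C^m$ agrees on that subset with a compactly supported Hamiltonian diffeomorphism.

\begin{lemma}\label{lem:split}
Let $a>0$ and $c=(c_1,\dots,c_m)$ with $m\ge0$. Then $E(a,c)\st(1+\varepsilon)^2E(2a,3a,c)$ for every $\varepsilon>0$.
\end{lemma}

\begin{proof}
Fix $R$. By Proposition \ref{prop:trefoil} and the extension principle, there is a compactly supported Hamiltonian $H_s$ on $\C^3$ whose time one map $\Phi$ sends $P(a,R,R)$ into $(1+\varepsilon)E(2a,3a)\times\C$. For $w\in E(c)$ put $q(w)=\sum\pi|w_j|^2/c_j$ and $r(w)=1+\varepsilon-q(w)$, so that $r>\varepsilon$. On $\C^3\times E(c)$ consider the Hamiltonian
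\[
r(w)\,H_s\bigl(z/\sqrt{r(w)}\bigr).
\]
Its flow preserves each $|w_j|$, and its time one map acts on $z$ as $z\mapsto\sqrt r\,\Phi(z/\sqrt r)$.

If $(z_1,w)\in E(a,c)$ and $(z_2,z_3)\in P^2(\varepsilon R)$, then $z\in r(w)P(a,R,R)$. The image $(z',w')$ of this point therefore satisfies
\[
\frac{\pi|z_1'|^2}{2a}+\frac{\pi|z_2'|^2}{3a}+q(w')<(1+\varepsilon)r(w)+q(w)\le(1+\varepsilon)^2 .
\]
As $R$ is arbitrary, the lemma follows.
\end{proof}

Let $\kappa=1.2692\ldots$ be the solution of $2^{-1/\kappa}+3^{-1/\kappa}=1$. Repeated splitting yields the statement in the title of this section.

\begin{theorem}\label{thm:ball}
For every $k\ge1$ we have $D(1)\st B^{2k}(4k^\kappa)$.
\end{theorem}

\begin{proof}
Put $T=k^\kappa$. Start from the list $(1)$ and, as long as it contains an entry $a\le T$, replace that entry by $2a,3a$. The process ends with a list $(a_1,\dots,a_m)$ of numbers in $(T,3T]$. The sum $\sum a_j^{-1/\kappa}$ equals $1$ throughout, and at the end each of its terms is less than $1/k$. Hence $m>k$. Finitely many applications of Lemma \ref{lem:split} with small $\varepsilon$ give
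\[
D(1)\st\tfrac43E(a_1,\dots,a_m)\subset B^{2k}(4T)\times\C^{m-k}.\qedhere
\]
\end{proof}

\section{Balls can be traded for cubes}\label{sec:cube}

At a point of $B^{2k}(4k^\kappa)$ the average of the numbers $\pi|z_j|^2$ is less than $4k^{\kappa-1}$, but any one of them may be $k$ times larger. The aim of this section is to squeeze these exceptional coordinates. Consider the open set
\[
X_{k,s}(c)=\{z\in\C^k:\ \pi|z_j|^2\ge c\text{ for at most $s$ indices } j\}.
\]
It contains $B^{2k}(sc)$.

The surface $\Sigma$ immerses in the plane with one crossing. Guth \cite[Lemma 3.1]{guth} removes the crossing by displacing a catalyst over one of the two sheets. For $\Sigma^k$ we have to separate $2^k$ sheets, which we think of as binary words of length $k$. If at most $s$ coordinates can be at a crossing simultaneously, it is enough to separate words that differ in at most $s$ places. A parity check matrix does this, with one catalyst for each row, and the area needed in the $j$--th plane is proportional to the weight of the $j$--th column.

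The matrix is provided by the following standard fact about expanders and low density codes, cf.\ \cite{SS}.

\begin{lemma}\label{lem:code}
Let $1\le s\le k$ be integers, $d=\lceil\log_2k\rceil+2$ and $q=16sd$. There are sets $N_1,\dots,N_k\subset\{1,\dots,q\}$ with $d$ elements each and the following property. For every nonempty $J\subset\{1,\dots,k\}$ with $|J|\le s$, some element belongs to $N_j$ for exactly one $j\in J$.
\end{lemma}

\begin{proof}
Divide $\{1,\dots,q\}$ into $d$ blocks of size $16s$. Form each $N_j$ by choosing one element in each block, uniformly and independently.

Fix $J$ with $|J|=m\le s$, and fix a block. If no element of the block is chosen exactly once by the indices in $J$, then at least $m/2$ of these indices repeat the choice of a smaller index in $J$. Whatever the earlier choices are, a repetition has probability at most $1/16$. So this event has probability at most $2^m16^{-m/2}=2^{-m}$, and it occurs in all the blocks with probability at most $2^{-md}$. The probability that the property fails for some $J$ is then at most $\sum_{m\ge1}k^m2^{-md}\le\sum_{m\ge1}4^{-m}<1$.
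\end{proof}

Next we fix the immersion. Enlarge $\Sigma$ to $\Sigma^+=\{0<t<1\}\cup\{-1<p<2\}\subset(\R/10\Z)^2$. Embed a neighborhood of the annulus $\{-1\le p\le2\}$ in the plane as a round annulus, preserving area. The rest of $\Sigma^+$ is a band over $0<t<1$ that joins the two boundary circles. Realize it as an embedded band in the plane that leaves the outer circle, passes over the annulus once, inside the sector $6<t<7$, and reaches the inner circle from within. Choose its width so that it has the correct total area. By Moser's argument it has an area preserving parametrization that agrees with the given one near its two ends.

We obtain a constant $A$ and a symplectic immersion $\iota\colon\Sigma^+\to D(A)$ such that
\begin{equation}\label{eq:crossing}
\begin{gathered}
\text{if $\iota(\sigma)=\iota(\sigma')$ and $\sigma\ne\sigma'$, then one of the two points}\\
\text{has $t\in(6,7)$ and the other has $t\in(0,1)$.}
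\end{gathered}
\end{equation}

\begin{proposition}\label{prop:sparse}
Let $k,s,d,q$ be as in Lemma \ref{lem:code}. For every $c>0$,
\[
X_{k,s}(c)\times P^q(c/d)\st P^k(Ac).
\]
\end{proposition}

\begin{proof}
By scaling we may assume that $c=1$. Let $W\subset\Sigma^k$ be the open set of points with at most $s$ coordinates outside $Q$. Take a bounded open subset of $X_{k,s}(1)\times\C$. For $j=1,\dots,k$ in turn, apply Lemma \ref{lem:wrap} to the coordinate $z_j$ and the last coordinate, with a large enough $R$ each time. A coordinate with $\pi|z_j|^2<1$ is sent to $Q$, so we get an embedding in $W\times\C$. It remains to prove that
\[
W\times P^q(1/d)\into P^k(A)\times\C^q .
\]

Identify $P^q(1/d)$ with $\{0<h_i<1/d,\ 0<\theta_i<1\}$, with the form $\sum_{i=1}^q dh_i\wedge d\theta_i$. Put $H_j=\sum_{i\in N_j}h_i$, so that $0<H_j<1$. Take a smooth function $\chi\colon\R/10\Z\to[0,1]$ that is supported in $(3,10)$, equals $1$ on $[6,7]$ and satisfies $|\chi'|\le1$. Consider the map that fixes all the $t_j$ and $h_i$ and replaces $p_j$ and $\theta_i$ by
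\[
\hat p_j=p_j+\chi'(t_j)H_j,\qquad \hat\theta_i=\theta_i+\sum_{j\,:\,i\in N_j}\chi(t_j).
\]
It is the translation by the differential of $\sum_j\chi(t_j)H_j$, so it is symplectic and injective. Where $\chi'(t_j)\ne0$ we have $0<p_j<1$, hence $-1<\hat p_j<2$. Thus $(t_j,\hat p_j)\in\Sigma^+$ in all cases, and
\[
(t,p,h,\theta)\longmapsto\bigl(\iota(t_1,\hat p_1),\dots,\iota(t_k,\hat p_k),\,h,\,\hat\theta\bigr)
\]
is a symplectic immersion of $W\times P^q(1/d)$ in $P^k(A)\times\C^q$.

We claim that it is injective. Suppose that $(t,p,h,\theta)$ and $(t',p',h',\theta')$ have the same image, and let
\[
J=\{j:(t_j,\hat p_j)\ne(t_j',\hat p_j')\}.
\]
For $j\notin J$ we have $\chi(t_j)=\chi(t_j')$. For $j\in J$, property \eqref{eq:crossing} shows that $\chi(t_j)-\chi(t_j')=\pm1$ and that $(t_j,p_j)\notin Q$. In particular $|J|\le s$. If $J$ were nonempty, Lemma \ref{lem:code} would give an index $i$ that lies in $N_j$ for exactly one $j\in J$. The equality $\hat\theta_i=\hat\theta_i'$ would then read $\theta_i-\theta_i'=\pm1$, which is impossible. So $J$ is empty, and the two points coincide.
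\end{proof}

The number $q$ of catalysts is much smaller than $k$ when $s$ is. They can therefore be supplied by induction.

\begin{theorem}\label{thm:cube}
Let $\alpha\ge0$. If $\beta(k)\le k^{1+\alpha+o(1)}$, then $\gamma(k)\le k^{\alpha+o(1)}$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:ball}, $\gamma(k)\le\beta(k)<\infty$ for every $k$. Let $k,s,d,q$ be as in Lemma \ref{lem:code}, and take numbers $B>\beta(k)$ and $\Gamma>\gamma(q)$. Lemma \ref{lem:split} gives $D(1)\st\frac43E(2,3)\subset D(4)\times D(4)$. With $c=4\max\{B/s,\,d\,\Gamma\}$ we get
\[
D(1)\st D(4)\times D(4)\st B^{2k}(4B)\times P^q(4\Gamma)\subset X_{k,s}(c)\times P^q(c/d)\st P^k(Ac).
\]
Consequently
\begin{equation}\label{eq:recursion}
\gamma(k)\le4A\max\{\beta(k)/s,\ d\,\gamma(q)\}.
\end{equation}

Fix $0<\varepsilon<1$, put $\alpha'=\alpha+2\varepsilon$ and choose $s=\lceil k^{1-\varepsilon}\rceil$, so that $q\le32dk^{1-\varepsilon}$. Since $d=O(\log k)$ and $\alpha'>0$, there is $k_0$ such that for all $k\ge k_0$
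\[
q<k,\qquad 4A\beta(k)/s\le k^{\alpha'},\qquad 4Ad\,q^{\alpha'}\le k^{\alpha'} .
\]
Take $K_0\ge1$ such that $\gamma(k)\le K_0k^{\alpha'}$ for $k<k_0$. By \eqref{eq:recursion} and induction, the same inequality holds for every $k$.
\end{proof}

\section{Extension to arbitrary polydisks}

A stable embedding gives no control on the auxiliary coordinates, neither on their number nor on their size. We recover that control by using a single stable embedding many times in parallel. The remaining steps only require Guth's theorem in bounded dimension, which we state in terms of areas.

\begin{theorem}[Guth {\cite[Theorem 1]{guth}}]\label{thm:guth}
For every $m$ there is $G_m\ge1$ such that $P(a)\into P(b)$ whenever $a,b\in\R^m_{>0}$ satisfy $G_m\min_ja_j\le\min_jb_j$ and $G_m\,a_1\cdots a_m\le b_1\cdots b_m$.
\end{theorem}

We take $G_m$ to be nondecreasing in $m$. As a special case, if $c\in\R^m_{>0}$, $t=\min_jc_j$ and $G\ge G_m$, then
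\begin{equation}\label{eq:gather}
P(c)\into P^{m-1}(Gt)\times D(V),\qquad V=Gt\prod_j(c_j/t)\ge Gt.
\end{equation}
The volume of the target is $G^m\vol P(c)$.

Fix $k\ge2$ and $\Gamma\ge1$ such that $D(1)\st P^k(\Gamma)$, and put $\ell=2G_3\Gamma$.

\begin{lemma}\label{lem:block}
There are $m\ge k$ and $M\ge1$ with the following property. Every polydisk $P\subset\C^m$ with smallest factor $t$ embeds in a polydisk of volume at most $M\vol P$ whose smallest factor is $\ell t$ and occurs at least $k$ times.
\end{lemma}

\begin{proof}
We may assume that $t=1$. Let $N\ge k$ be an integer as in Definition \ref{def:stable} for $D(1)\st P^k(\Gamma)$, and let $m=N+1$. The polydisk $D(1)\times P^{N-1}(G_N)$ is relatively compact in $D(2)\times\C^{N-1}$. Hence there is $R\ge2\Gamma$ such that
\begin{equation}\label{eq:fixed}
D(1)\times P^{N-1}(G_N)\into P^k(2\Gamma)\times P^{N-k}(R).
\end{equation}

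Apply \eqref{eq:gather} to the smallest factor of $P$ and two others, and multiply the remaining factors by $G_3$. This embeds $P$ in $D(G_3)\times P(c)$, where $c\in\R^N_{>0}$ has minimum $G_3$. Applying \eqref{eq:gather} to $P(c)$ we get
\[
P\into D(G_3)\times P^{N-1}(G_3G_N)\times D(V),\qquad V\ge G_3 .
\]
Now apply \eqref{eq:fixed}, dilated by $G_3$, to the first $N$ factors, and multiply $V$ by $2\Gamma$. The result has $k$ factors equal to $\ell$ and none smaller. Each step multiplied the volume by a number that does not depend on $P$.
\end{proof}

\begin{proposition}\label{prop:unstable}
We have $C_n=O(n^{\log\ell/\log k})$.
\end{proposition}

\begin{proof}
Let $a,b\in\R^n_{>0}$ satisfy \eqref{eq:necessary}, and normalize them so that $\min_ja_j=1$.

\smallskip
\emph{Step 1: a positive proportion of the factors is made small.} Let $r\ge0$ be the least integer with $mk^r>n$. Since $k\le m$, we have $k^r\le n$. We construct embeddings $P(a)=P_0\into P_1\into\dots\into P_r$, where the smallest factor of the polydisk $P_i$ is $\ell^i$ and occurs at least $k^i$ times.

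For $i<r$ we have $mk^i\le n$. So we can form $k^i$ disjoint groups of $m$ factors of $P_i$, each containing a factor equal to $\ell^i$. Apply Lemma \ref{lem:block} to each group and multiply the other factors by $\ell$. This gives $P_{i+1}$, and $\vol P_{i+1}\le\ell^nM^{k^i}\vol P_i$. Put $L=\ell^r$. As $1+k+\dots+k^{r-1}\le k^r\le n$, we obtain
\[
L\le n^{\log\ell/\log k},\qquad \vol P_r\le(LM)^n\vol P(a).
\]

\smallskip
\emph{Step 2: all the factors but one are made small.} More than $n/m$ factors of $P_r$ are equal to $L$. Divide all the factors into groups of size at most $m$, each containing one of these. Apply \eqref{eq:gather} with $G=G_{m+1}$ to the first group. Add the resulting long factor to the second group, apply \eqref{eq:gather} again, and continue in this way. The sizes of the enlarged groups add up to at most $2n$. With $u=GL$ we obtain
\[
P(a)\into P^{n-1}(u)\times D(V),\qquad u^{n-1}V\le(G^2LM)^n\vol P(a).
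\]

\smallskip
\emph{Step 3: the long factor is folded.} Put $b_j'=G^2LM\,b_j$. By \eqref{eq:necessary}, $b_j'\ge u$ for all $j$ and $u^{n-1}V\le b_1'\cdots b_n'$. Define $V_0=V$ and $V_j=\max\{G_2u,\ uV_{j-1}/b_j'\}$. Theorem \ref{thm:guth} gives
\[
P(u,V_{j-1})\into P(G_2b_j',V_j),\qquad j=1,\dots,n-1.
\]
Since $u/b_j'\le1$, induction shows that
\[
V_{n-1}\le\max\Bigl\{G_2u,\ \frac{u^{n-1}V}{b_1'\cdots b_{n-1}'}\Bigr\}\le G_2b_n' .
\]
Thus $P(a)\into G_2P(b')$, and so $C_n\le G_2G^2M\,n^{\log\ell/\log k}$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:equivalence}]
Assume that $\beta(k)\le k^{1+\alpha+o(1)}$ and fix $\varepsilon>0$. By Theorem \ref{thm:cube} there is $k\ge2$ such that $\gamma(k)<k^{\alpha+\varepsilon}$ and $2G_3\le k^\varepsilon$. Proposition \ref{prop:unstable} with $\Gamma=k^{\alpha+\varepsilon}$ gives $C_n=O(n^{\alpha+2\varepsilon})$.

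Conversely, let $C>C_{k+1}$. For every $R\ge1$,
\[
D(1)\times P^k(R)\into P^k(C)\times D(CR^k)\subset B^{2k}(kC)\times\C .
\]
Hence $\beta(k)\le k\,C_{k+1}$, which gives the other implication.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:ball} we can apply Theorem \ref{thm:equivalence} with $\alpha=\kappa-1<0.27$. Thus $C_n<n^{0.27}$ for all large $n$. Every $C_n$ is finite, so there is $K$ such that $C_n<Kn^{0.27}$ for all $n$.
\end{proof}

\end{document}
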